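\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\p}{\partial}
\newcommand{\ud}{\,\mathrm{d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cT}{\mathcal{T}}
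\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vphi}{\varphi}

\title{The sharp integrability threshold for the Stokes-transport system in bounded domains and in the infinite strip}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Stokes-transport system is known to be globally well-posed for bounded densities in bounded domains of $\R^d$, $d=2,3$, and in the infinite strip. We prove that uniqueness holds in $L^q$ if and only if $q\geq d$. Global existence and uniqueness extend to the weak space $L^{d,\infty}$, which contains $|x|^{-1}$. On the other hand, some data bounded by $|x|^{-1}|\log|x||^\alpha$ give rise to uncountably many renormalized solutions, without any external force. Such data are dense in $L^q$ for every $q<d$. The non-uniqueness also holds in $\R^3$. It comes from a cascade of Rayleigh--Taylor instabilities running from small to large scales.
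\end{abstract}

\section{Introduction}

We study the Cauchy problem for the Stokes-transport system
\begin{equation}\label{eq:st}
\left\{\begin{array}{rcll}
\p_t\rho+u\cdot\nabla\rho&=&0&\text{in }\R_+\times\Omega,\\
-\Delta u+\nabla p&=&-\rho e_z&\text{in }\R_+\times\Omega,\\
\div u&=&0&\text{in }\R_+\times\Omega,\\
u&=&0&\text{on }\R_+\times\p\Omega,\\
\rho|_{t=0}&=&\rho_0&\text{in }\Omega.
\end{array}\right.
\end{equation}
It describes a very viscous fluid set in motion by the variations $\rho$ of its density, gravity pointing along $-e_z$. The set $\Omega$ is a bounded $C^2$ domain of $\R^d$, $d=2$ or $3$, or the strip $\R\times(0,1)$. In the strip we add the flux condition $\int_0^1u_1\ud z=0$. For non-uniqueness we also allow $\Omega=\R^3$.

In $\R^3$, well-posedness goes back to H\"ofer \cite{hofer} and Mecherbet \cite{mecherbet}. Leblond \cite[Theorems 1.1 and 1.2]{leblond} proved that in bounded domains and in the strip every $\rho_0\in L^\infty$ has a unique global solution, with bounded density and Lipschitz velocity. Unbounded densities were then treated in $\R^3$. Mecherbet and Sueur \cite{ms} obtained uniqueness for probability densities in $L^q$, $q\geq3$. Inversi \cite{inversi} obtained it in a Yudovich-type refinement of $L^3$, and constructed Lagrangian solutions for $L^1$ data. We refer to Cobb \cite{cobb} for fractional versions of the system. In \cite[Section 2.4]{ms} it is asked whether the $L^q$ theory extends to domains with boundary, and whether well-posedness extends to lower regularity within renormalized or Lagrangian solutions. We know of no earlier example of non-uniqueness for \eqref{eq:st}.

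We first extend the theorems of \cite{leblond} to the critical space. The subscript $\uloc$ stands for uniformly local norms and can be dropped when $\Omega$ is bounded.

\begin{theorem}\label{thm:1}
Let $\Omega$ be a bounded $C^2$ domain of $\R^d$, $d=2,3$, or the strip. For every $\rho_0\in L^{d,\infty}_\uloc(\Omega)$, the system \eqref{eq:st} has a unique solution with $\rho\in L^\infty_\loc(\R_+;L^{d,\infty}_\uloc(\Omega))$. Its velocity is log-Lipschitz. If $\rho_0\in L^q_\uloc(\Omega)$ with $d\leq q\leq\infty$, then $\rho\in L^\infty_\loc(\R_+;L^q_\uloc(\Omega))$.
\end{theorem}

This covers singularities of size $|x-x_0|^{-1}$. Our main result is that an additional power of a logarithm destroys uniqueness.

\begin{theorem}\label{thm:2}
There exists $\alpha=\alpha(d)>0$ with the following property. Let $\Omega$ be as in Theorem \ref{thm:1}, or $\Omega=\R^3$. Let $x_0\in\Omega$, $\delta>0$, and let $\rho_*\in L^\infty(\Omega)$ have compact support in $\Omega\setminus\{x_0\}$. There exists $\rho_0$ with
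\[
|\rho_0(x)-\rho_*(x)|\leq\frac{\big|\log|x-x_0|\big|^\alpha}{|x-x_0|}\,\mathbf 1_{|x-x_0|<\delta}
\]
such that, for every $\tau>0$, the system \eqref{eq:st} has uncountably many global solutions which are pairwise distinct on $[0,\tau]$. These solutions are renormalized, belong to $C(\R_+;L^q(\Omega))$ for all $1\leq q<d$, and are equimeasurable with $\rho_0$ at all times.
\end{theorem}

The right-hand side above tends to $0$ in $L^q$ as $\delta\to0$ when $q<d$. The two theorems therefore give a complete answer in the Lebesgue scale.

\begin{corollary}
Let $\Omega$ be as in Theorem \ref{thm:1} and $1\leq q\leq\infty$. Solutions of \eqref{eq:st} in $L^\infty_\loc(\R_+;L^q(\Omega))$ are unique for every $\rho_0\in L^q(\Omega)$ if and only if $q\geq d$. If $q<d$, the data with uncountably many solutions are dense in $L^q(\Omega)$.
\end{corollary}

Theorem \ref{thm:1} uses known tools: we run the Osgood argument of \cite{ms}, replacing the explicit kernel by duality. Theorem \ref{thm:2} rests on the scaling $\rho\mapsto\lambda r^{-1}\rho(\lambda t,x/r)$. When $q<d$, it allows a small blob to evolve arbitrarily fast while having a small $L^q$ norm. We place infinitely many blobs along a vertical line, the smaller ones being faster. Each is a wide, thin, nearly hydrostatic layer subject to the Rayleigh--Taylor instability. We keep finitely many layers and tune the datum so that each stays nearly at rest for a long time on its own time scale. We then add a perturbation at the next scale. It destabilizes the smallest layer, which destabilizes the next one, and so on. As the number of layers grows, the perturbation disappears from the datum but its effect on each fixed layer does not.

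This general scheme (a reference solution, a seed at the finest scale, a relay of instabilities, a compactness argument) was introduced for the unforced two-dimensional Euler equation by Choi \cite{choi}, by Hou, Qin, Song and Zhang \cite{hou}, and by Coiculescu \cite{coi}, after Vishik's work with forcing \cite{vishik}. The tuning of the reference solution has a counterpart in \cite{hou}. These papers use steady vortices or configurations of concentrated vortices. Here viscosity excludes non-zero compactly supported steady states, and we have no description of a layer once it has become unstable. Two observations take the place of these tools. First, a layer acts at a distance through its first moment, whose vertical component is its potential energy. This energy decreases, a property also used in the long-time theory \cite{dgl,park}. The signal sent by a destabilized layer therefore has a sign and persists. Second, a flat layer is almost insensitive to this signal, so we add to it a small oscillating density which converts the signal into the most unstable mode.

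\begin{remark}
Our data change sign, as is allowed in \cite{leblond}. We do not know whether uniqueness fails for non-negative densities, the setting of \cite{ms,inversi}. Our exponent $\alpha$ is very large, and we do not determine the best one.
\end{remark}

Theorem \ref{thm:1} is proved in Section \ref{sec:wp} and Theorem \ref{thm:2} in Section \ref{sec:nu}. Each section treats the Stokes problem first, then the evolution, and ends with the proof of its theorem. Three lemmas on the layer are proved in the appendix.

\subsection*{Definitions and notations}
We write $x=(x_h,z)\in\R^{d-1}\times\R$, $B_r=B(0,r)$ and $(\nabla v)_{ij}=\p_jv_i$. The push-forward of the signed measure $\rho\ud x$ by $X$ is $X_\#\rho$. In the strip, $\Omega_k=(k,k+1)\times(0,1)$ for $k\in\mathbf Z$. For bounded $\Omega$, we set $\Omega_0=\Omega$ and $\Omega_k=\emptyset$ otherwise. A uniformly local norm is the supremum over $k$ of the norms on $\Omega_k$. We denote by $\cS f$ the Stokes velocity generated by the force $f$, with the conditions above. A \emph{solution} is a density $\rho\in L^\infty_\loc(\R_+;L^q_\uloc)$, for some $q>d/2$, which satisfies the transport equation with $u=-\cS(\rho e_z)$ in the weak sense on $\R_+\times\R^d$, after extension by zero. In $\R^3$ we only consider densities which are compactly supported on bounded time intervals. The symbols $\lesssim$, $\simeq$ and $O(\cdot)$ hide constants, also written $C$ or $c$, which may change from line to line.

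\section{Well-posedness for critical densities}\label{sec:wp}

\subsection{Preliminaries on the Stokes problem}

In this subsection $\Omega$ is a bounded $C^2$ domain or the strip.

\begin{lemma}\label{lem:decay}
There exists $c_0>0$ such that, for $1<q<\infty$ and $f\in L^q(\Omega)$ supported in $\Omega_j$,
\[
\|\cS f\|_{W^{2,q}(\Omega_k)}\leq C_qe^{-c_0|j-k|}\|f\|_{L^q}.
\]
\end{lemma}

\begin{proof}
For bounded $\Omega$ this is \cite[Theorem IV.6.1]{galdi}. In the strip we use the classical argument of \cite{ls}. Let $j=0$. Since $f\in H^{-1}$, we have $\cS f=\nabla^\perp\Psi$ with $\|\Psi\|_{H^2_0}\lesssim\|f\|_{L^q}$. For $k\geq1$, test the equation with $\nabla^\perp(\eta\Psi)$, where $\eta(x_1)$ goes from $0$ to $1$ on $[k,k+1]$. By Poincar\'e's inequality in $z$, the quantities $e_k=\int_{x_1>k}|\nabla^2\Psi|^2$ satisfy $e_{k+1}\leq C(e_k-e_{k+1})$. They decay geometrically, and the same holds for $x_1<0$. Local regularity, obtained by cutting off as in \cite[Section 3.1]{leblond}, bounds the $W^{2,q}(\Omega_k)$ norm by the $H^1$ norm of $\cS f$ and the $L^q$ norm of $f$ on the neighbouring cells.
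\end{proof}

Hence $\cS f=\sum_j\cS(f\mathbf 1_{\Omega_j})$ maps $L^q_\uloc$ into $W^{2,q}_\uloc$. Set $\omega(r)=r\log(e+1/r)$, an increasing concave function.

\begin{lemma}\label{lem:ll}
Let $\varpi=1$ or $\varpi=e^{-c_0|x_1|/2}$, and let $\|f\|_{L^{d,\infty}_\uloc}\leq1$. Then $v=\cS(\varpi f)$ satisfies
\[
|v(x)|\lesssim\varpi(x),\qquad|v(x)-v(y)|\lesssim\varpi(x)\,\omega(|x-y|)\quad\text{for }|x-y|\leq1.
\]
\end{lemma}

\begin{proof}
Suppose first that $f$ is supported in $\Omega_j$. Write $f=\sum_{i\geq0}f_i$, where $f_0=f\mathbf 1_{|f|\leq1}$ and $f_i=f\mathbf 1_{2^{i-1}<|f|\leq2^i}$, so that $\|f_i\|_{L^q}\lesssim2^{i(1-d/q)}$. Apply Lemma \ref{lem:decay} with $q=3d/4$ and $q=3d/2$. Up to the factor $Ce^{-c_0|j-k|}$, the norms of $\cS f_i$ near $\Omega_k$ are at most $2^{-i/3}$ in $C^{0,2/3}$ and $2^{i/3}$ in $C^{1,1/3}$. By interpolation the Lipschitz norm is bounded. Since $\sum_i\min(r,2^{-i/3}r^{2/3})\lesssim\omega(r)$ for $r\leq1$, it remains to sum over $j$ with the weight $\varpi$.
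\end{proof}

\subsection{Preliminaries on the transport equation and compactness}

We use the following result of DiPerna and Lions \cite{dl}.

\begin{proposition}[DiPerna--Lions]\label{prop:dl}
Let $1<q<\infty$, and let $u\in L^\infty_\loc(\R_+;L^\infty\cap W^{1,q'}_\loc(\R^d))$ be divergence-free. Every weak solution $\rho\in L^\infty_\loc(\R_+;L^q_\loc)$ of the transport equation is renormalized. It equals $X(t)_\#\rho_0$, where $X$ is the measure-preserving flow of $u$, defined almost everywhere.
\end{proposition}

It applies to any solution of \eqref{eq:st} with $q$ close to $d$, because $W^{2,q}_\loc\subset W^{1,q'}_\loc$ for such $q$.

\begin{lemma}\label{lem:comp}
Let $d/2<q<\infty$, and let $(\rho^N)$ be solutions bounded in $L^\infty(0,T;L^q_\uloc)$ for each $T$. If $\Omega=\R^3$, assume that on each $[0,T]$ their supports lie in a common ball. Then a subsequence converges to a solution. The densities converge weakly in $L^q_\loc$, locally uniformly in time, and the velocities converge locally uniformly.
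\end{lemma}

\begin{proof}
The velocities are bounded, so the transport equation makes $(\rho^N)$ weakly equicontinuous in time. By Lemma \ref{lem:decay} and the compact embedding $W^{2,q}\subset C^0$, weak convergence of the densities implies locally uniform convergence of the velocities. In $\R^3$ this follows from the Oseen kernel. We can then pass to the limit in $\rho^Nu^N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

\paragraph{Existence:} Truncate $\rho_0$ at height $N$, and let $(\rho^N,u^N)$ be the solution given by \cite{leblond}. For bounded $\Omega$, the norm of $\rho^N$ in $L^{d,\infty}$ is conserved. In the strip, set $b(t)=1+\int_0^t\|u^N\|_{L^\infty}$. The fluid lying in one cell at time $t$ comes from at most $Cb(t)$ cells. Therefore
\[
b'(t)\lesssim\|\rho^N(t)\|_{L^{2,\infty}_\uloc}\lesssim b(t)^{1/2}\|\rho_0\|_{L^{2,\infty}_\uloc},
\]
and $b(t)\leq C(1+t)^2$ uniformly in $N$. The same count bounds the $L^q_\uloc$ norm when $\rho_0\in L^q_\uloc$. Lemma \ref{lem:comp} yields a global solution, whose velocity is log-Lipschitz by Lemma \ref{lem:ll}.

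\paragraph{Uniqueness:} Let $(\rho_i,u_i)$, $i=1,2$, be two solutions on $[0,T]$, with flows $X_i$. By Proposition \ref{prop:dl}, $\rho_i(t)=X_i(t)_\#\rho_0$. With $\varpi=e^{-c_0|x_1|/2}$, the measure $\mu=|\rho_0|\varpi\ud x$ is finite. Set $Q(t)=\int|X_1-X_2|\ud\mu$. The displacements $|X_i(t,x)-x|$ are bounded, so Lemma \ref{lem:ll} gives
\[
Q'\lesssim\int\omega(|X_1-X_2|)\ud\mu+\int|u_1-u_2|\,|\rho_2|\,\varpi.
\]
The last integral equals $\int(u_1-u_2)\cdot\varpi f$ for some $f$ with $|f|\leq|\rho_2|$. Let $v=\cS(\varpi f)$. By the symmetry of $\cS$ and Lemma \ref{lem:ll}, this integral is
\[
-\int(\rho_1-\rho_2)v_z=\int\rho_0\,(v_z\circ X_2-v_z\circ X_1)\lesssim\int\omega(|X_1-X_2|)\ud\mu.
\]
Jensen's inequality gives $Q'\lesssim\omega(Q)$, and Osgood's lemma gives $Q=0$. Hence $\rho_1=\rho_2$. \qed

\section{Non-uniqueness below the critical exponent}\label{sec:nu}

Subsections \ref{ss:stokes} and \ref{ss:layer} concern a single layer in $\R^d$, of thickness of order $1$ and width $R$. There, $R$ is large and all constants are independent of $R$. We fix
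\[
s=2000,\qquad\kappa=\frac1{100(s+5)},\qquad T=R^\kappa.
\]

\subsection{The Stokes problem around a layer}\label{ss:stokes}

\subsubsection{The kernel}
Let $K=-\mathcal Oe_z$, where $\mathcal O$ is the Oseen tensor, equal to
\[
\frac1{4\pi}\Big(-\log|x|\,I+\frac{x\otimes x}{|x|^2}\Big)\ \text{ if }d=2,\qquad\frac1{8\pi}\Big(\frac I{|x|}+\frac{x\otimes x}{|x|^3}\Big)\ \text{ if }d=3.
\]
A density with compact support in $\Omega$ generates the velocity $\int(K(x-y)+K_\reg(x,y))\rho(y)\ud y$. The kernel $K_\reg$ is divergence-free in $x$, and smooth on $\Omega\times\Omega$ by interior regularity.

We have $|K(x)-K(x')|\lesssim|x-x'|(|x|^{1-d}+|x'|^{1-d})$. Set $\Lambda(\rho)=\sup_x\int|x-y|^{1-d}|\rho(y)|\ud y$. If $\rho=X_\#\rho_0$ and $\rho'=X'_\#\rho_0$ with $X,X'$ injective, it follows that
\begin{equation}\label{eq:K}
|K*\rho(x)-K*\rho'(x')|\lesssim\big(\Lambda(\rho)+\Lambda(\rho')\big)\sup_{y\in\supp\rho_0}\big|(x-X(y))-(x'-X'(y))\big|.
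\end{equation}
By Picard iteration and Gronwall's inequality, bounded compactly supported data in $\R^3$ thus have a unique global solution, whatever their sign. In the same way, bounded compactly supported solutions of
\begin{equation}\label{eq:driven}
\p_t\rho+\big(u-u(t,0)+w\big)\cdot\nabla\rho=0,\qquad u=K*\rho,
\end{equation}
are unique when $w$ is a given Lipschitz divergence-free field on a ball containing their supports.

\subsubsection{The layer and the functional spaces}

The next lemma, proved in Appendix \ref{ap:profile}, provides a stratification $P_0'(z)$, its largest growth rate $\sigma$, and a corresponding mode.

\begin{lemma}\label{lem:profile}
There exist $P_0\in C_c^\infty(-1,1)$ with $\int P_0=0$, numbers $\sigma,k>0$, a real Schwartz function $\psi$, and $\beta\in C_c^\infty(\R\setminus\supp P_0'')$ such that
\[
\sigma(k^2-\p_z^2)^2\psi=k^2P_0''\psi,\qquad\int\beta\,(k^2\psi-\psi'')>0,
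\]
and $\int P_0''\xi_z^2\leq\sigma\int|\nabla\xi|^2$ for every divergence-free $\xi\in H^1(\R^d)$.
\end{lemma}

Fix an even $\chi\in C_c^\infty(\R^{d-1};[0,1])$, supported in the unit ball and equal to $1$ on the ball of radius $1/2$. Write $\chi_R=\chi(x_h/R)$. The \emph{layer} is the density
\[
\varrho=\p_zP-\Delta^2g,\qquad P=P_0(z)\chi_R^2,\qquad g=R^{-3/4}\beta(z)\cos(kx_1)\chi_{R/4}.
\]
It is bounded, has zero mean, and is supported in $\{|x_h|\leq R,\ |z|\leq C\}\subset B_{2R}$. Let $\cP g=\nabla\p_zg-e_z\Delta g$. This field is divergence-free, and
\begin{equation}\label{eq:pol}
\int\nabla\cP g:\nabla\vphi=\int\Delta^2g\;\vphi_z\qquad\text{whenever }\div\vphi=0.
\end{equation}
So the term $-\Delta^2g$ generates the velocity $\cP g$, supported where $\nabla^2P=0$. It does not disturb the rest of the layer until it is deformed by an external strain.

Let $D=(\p_1,\p_z)$ if $d=2$ and $D=(\p_1,R\p_2,\p_z)$ if $d=3$. Set
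\[
\|f\|_j^2=R^{2-d}\sum_{|a|\leq j}\|D^af\|_{L^2}^2,
\]
and let $\langle\cdot,\cdot\rangle$ be the inner product of $\|\cdot\|_0$. For $d=3$ this is the $H^j$ norm of $f(x_1,Rx_2,z)$. Hence, in both dimensions,
\begin{equation}\label{eq:alg}
\begin{gathered}
\|f\|_{L^\infty}\lesssim\|f\|_2\lesssim\|f\|_0^{1-2/s}\|f\|_s^{2/s},\qquad\|fh\|_0\lesssim\|f\|_2\|h\|_0,\\
\|fh\|_j\lesssim\|f\|_2\|h\|_j+\|f\|_j\|h\|_2\quad(2\leq j\leq s).
\end{gathered}
\end{equation}
Bounded Fourier multipliers and the multiplication by $P$ are bounded for these norms, while $\|P\|_s\lesssim R^{1/2}$.

Let $\cG_j$ be the space of matrix fields $G=\nabla\xi$ with $\|G\|_j<\infty$. We always normalize $\xi$ to vanish at the origin. Let $\Pi$ be the $L^2$-orthogonal projection of matrix fields onto trace-free gradients. For $G\in\cG_0$ one has $\|(1-\Pi)G\|_0=\|\tr G\|_0$.

Let $\Theta=\operatorname{diag}(-1,\dots,-1,1)$ and $G^\Theta(x)=\Theta G(\Theta x)\Theta$. We call a matrix field, or a constant matrix, \emph{even} if $G^\Theta=G$ and \emph{odd} if $G^\Theta=-G$. Finally we set
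\[
B=I-d\,e_z\otimes e_z,\qquad U=\nabla\cP g,\qquad Y=(1-d)U-2\Pi[B,U],\qquad LG=\Pi(PG^\top).
\]
Note that $\|U\|_s+\|Y\|_s\lesssim R^{-1/4}$. The operator $L$ is the linearization of the dynamics at the layer. The following lemma is proved in Appendix \ref{ap:lin}.

\begin{lemma}\label{lem:lin}
\begin{enumerate}
\item $LU=0$, and $L_0:=L\Pi$ is self-adjoint on $\cG_0$.
\item There is an even $\Phi=\Pi\Phi$ with $\|\Phi\|_0\lesssim1$, $\|(L_0-\sigma)\Phi\|_0\lesssim R^{-1}$ and $\langle Y,\Phi\rangle\simeq R^{-1/4}$.
\item For $0\leq t\leq T$, the norm of $e^{tL_0}$ on $\cG_0$ is at most $2e^{\sigma t}$, and that of $e^{tL}$ on $\cG_s$ is at most $R^{1/100}e^{\sigma t}$.
\item The operator $\p_t-L$ has a linear right inverse $\cI$ on $C([0,T];\cG_s)$, which preserves parity and has norm at most $R^{1/100}$.
\end{enumerate}
\end{lemma}

No initial condition is prescribed in the last item. This freedom removes the exponential growth.

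\subsubsection{The velocity in Lagrangian coordinates}

We deform the layer by maps $X=E(\id+\xi)$, where $E$ is a constant matrix close to $I$ and $G=\nabla\xi$. The next lemma is proved in Appendix \ref{ap:U}.

\begin{lemma}\label{lem:U}
There is a smooth map $\cU(E,G)\in\cG_s$, defined for $|E-I|<c$ and $G\in\cG_s$ with $\|G\|_2<c$, and Lipschitz on bounded sets, with the following properties.
\begin{enumerate}
\item If $\det E=1$ and $u=K*(X_\#\varrho)$, then $\cU(E,G)=\nabla(E^{-1}u\circ X)$. Moreover $\cU(E^\Theta,G^\Theta)=\cU(E,G)^\Theta$.
\item For $\|G\|_s<c$, the derivatives of $\cU$ of order at most two are $O(R^{1/2})$.
\item Let $|E-I|\leq R^{-1}$ and $R^{-1/4}\leq\eta<c$. Then $\|\cU(E,0)-U\|_s\lesssim R^{-1/2}$. If $\|G\|_s\leq\eta$ and $\|G'\|_2\leq\eta$, then
\[
\|\cU(E,G')-\cU(E,G)-L(G'-G)\|_j\lesssim\eta\|G'-G\|_j,\qquad j=0,s.
\]
\item For $\|G\|_s<c$, one has $\|\p_E\cU(I,G)B-Y\|_s\lesssim R^{-1/2}+\|LG\|_s+\|G\|_s^2$.
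\end{enumerate}
\end{lemma}

\subsection{Stability and instability estimates for one layer}\label{ss:layer}

The other layers will act through an external field $w$. Let $\cW$ be the space of divergence-free $w\in C([0,T];C^{s+3}(\overline B_{5R}))$ with $w(t,0)=0$, and let $[w]$ denote the $C^{s+3}(\overline B_{5R})$ norm at a given time. Set $\tilde w(y)=w(y)-\nabla w(0)y$. Cutting off the potential given by Poincar\'e's lemma, we obtain a divergence-free $\hat w$, linear in $\tilde w$, equal to $\tilde w$ on $B_{4R}$ and supported in $B_{5R}$. Consider the equations
\begin{equation}\label{eq:ode}
\dot E=\nabla w(t,0)E,\quad E(0)=I,\qquad\dot G=\cU(E,G)+f(w,E,G),
\end{equation}
where $f(w,E,G)=\nabla(E^{-1}\hat w\circ X)$. By Lemma \ref{lem:U}, a solution satisfies
\[
\p_tX=\big(u-u(t,0)+\nabla w(t,0)y+\hat w\big)\circ X.
\]
Hence $X_\#\varrho$ is supported in $B_{3R}$ and solves \eqref{eq:driven}. In addition, $\det(I+G)$ does not depend on time, and $R^{2-d}\|\nabla u\|_{L^2}^2\simeq\|\cU(E,G)\|_0^2$.

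The norm $\|\cdot\|_s$ is equivalent to the $H^s$ norm up to powers of $R$. By the chain rule there is thus $M_0=M_0(s,d)$ such that
\begin{equation}\label{eq:f}
\|f(w',E',G')-f(w,E,G)\|_s\leq R^{M_0}\Big([\tilde w'-\tilde w]+[w]\big(|E'-E|+\|G'-G\|_s\big)\Big)
\end{equation}
whenever $(E,G)$ and $(E',G')$ lie in the domain of $\cU$ and $\|G\|_s,\|G'\|_s\leq R^{52}$. We set
\[
M=M_0+300,\qquad\eps=R^{-M},\qquad\cW_\eps=\{w\in\cW:\ \sup_t[w]\leq\eps\}.
\]
For $w\in\cW_\eps$ we have $|E-I|\lesssim T\eps$, and $\|f\|_s\leq R^{-250}$ in the range of \eqref{eq:f}.

We first show that a suitable initial deformation keeps the layer nearly at rest.

\begin{proposition}\label{prop:quiet}
For each $w\in\cW_\eps$, the equations \eqref{eq:ode} have a solution $G_w\in C([0,T];\cG_s)$, depending continuously on $w$, such that $G_0$ is even and
\[
\|G_w-tU\|_s\leq R^{-2/5},\qquad\|G_w-G_0\|_s\leq R^{-200},\qquad R^{2-d}\int_0^T\|\nabla u\|_{L^2}^2\leq R^{-2/5}.
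\]
In particular $\|G_w\|_s\lesssim TR^{-1/4}$, and so $\|G_w\|_s\leq R^{-1/5}$.
\end{proposition}

\begin{proof}
Since $LU=0$, it suffices to find $G=tU+\Gamma$ with
\[
\Gamma=\cI\big(\cU(E,G)-U-LG+f(w,E,G)\big).
\]
Suppose that $\sup_t\|\Gamma\|_s\leq R^{-2/5}$, and apply Lemma \ref{lem:U}(3) with $\eta=CTR^{-1/4}$. The argument of $\cI$ is $O(T^2R^{-1/2})$, and its Lipschitz constant in $\Gamma$ is $O(TR^{-1/4})$. By Lemma \ref{lem:lin}(4), the right-hand side is a contraction of this ball. It depends continuously on $w$, and it preserves even fields when $w=0$. By Lemma \ref{lem:U}(2), replacing $w$ with $0$ changes it by $O(R^{1/100}(R^{1/2}T\eps+R^{-250}))$, which gives the second bound. The third follows from $\|\cU(E,G)\|_0\lesssim TR^{-1/4}$.
\end{proof}

We now show that an exponentially small change of the external field destabilizes the layer, provided that its component along $B$ has a sign.

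\begin{proposition}\label{prop:trig}
Let $w,w'\in\cW_\eps$, $\log^2R\leq S\leq T/2$ and $\gamma=e^{-\sigma S}$. Let $(E,G)$ be the solution of Proposition \ref{prop:quiet} for $w$. Let $(E',G')$ solve \eqref{eq:ode} for $w'$ with $G'(0)=G(0)$, and let $u'$ be its velocity. Let $[0,t_*]\subset[0,2S]$ be the largest interval on which $\|G'\|_2\leq R^{-1/20}$ and $\|G'\|_s\leq R^{52}$. Set
\[
\Xi(t)=\sup_{[0,t]}\big(|E'-E|+\|G'-G\|_s\big).
\]
Assume that on $[0,t_*]$
\begin{equation}\label{eq:H}
\big[w'(t)-w(t)-\gamma\big(h(t)B+B_{\rm o}(t)\big)y\big]\leq\eps\big(\gamma+\Xi(t)\big),
\end{equation}
where the scalar $h$ and the odd matrix $B_{\rm o}$ are continuous and satisfy
\begin{equation}\label{eq:h}
|h|+|B_{\rm o}|\leq R^5,\qquad h\geq-R^{-1/10},\qquad h(t)\geq1\ \text{ for }t\geq1.
\end{equation}
Then $R^{2-d}\int_0^{t_*}\|\nabla u'\|_{L^2}^2\geq2R^{-1/4}$.
\end{proposition}

\begin{proof}
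Set $\zeta=G'-G$ and $\eta=R^{-1/20}$. All times below lie in $[0,t_*]$. From \eqref{eq:ode}, \eqref{eq:f} and \eqref{eq:H} we get
\begin{equation}\label{eq:dE}
\Big|E'-E-\gamma\int_0^t(hB+B_{\rm o})\Big|+\|f(w',E',G')-f(w,E,G)\|_s\leq R^{-250}(\gamma+\Xi).
\end{equation}
In particular $\Xi(t)\lesssim TR^5\gamma+\sup_{[0,t]}\|\zeta\|_s$. We compare $\cU(E',G')$ with $\cU(E',G)$ by Lemma \ref{lem:U}(3), and the latter with $\cU(E,G)$ by Lemma \ref{lem:U}(2). This gives
\begin{equation}\label{eq:diff}
\|\dot\zeta-L\zeta\|_j\lesssim\eta\|\zeta\|_j+TR^{11/2}\gamma+R^{-240}\sup_{[0,t]}\|\zeta\|_s,\qquad j=0,s.
\end{equation}

\paragraph{Upper bound:} Let $A=\sup_te^{-\sigma t}\|\zeta(t)\|_s$. Duhamel's formula and Lemma \ref{lem:lin}(3) give $A\lesssim R^{1/100}T(\eta A+TR^{11/2}\gamma)$. Since $R^{1/100}T\eta\to0$, we obtain
\begin{equation}\label{eq:up}
\Xi(t)\leq R^6\gamma e^{\sigma t}.
\end{equation}
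As $S\geq\log^2R$, it follows that $t_*>S/2$ and $\Xi(S/2)\leq R^{-200}$.

\paragraph{Lower bound up to time $S/2$:} On $[0,S/2]$ both solutions are within $CR^{-200}$ of $(I,G_0)$. Taylor's formula, Lemma \ref{lem:U}(2), \eqref{eq:dE} and \eqref{eq:up} give, in $\cG_s$,
\[
\dot\zeta=\p_G\cU(I,G_0)\zeta+\gamma\,\p_E\cU(I,G_0)\int_0^t(hB+B_{\rm o})+O(R^{-100}\gamma e^{\sigma t}).
\]
Let $\cT(t,t')$ be the propagator of $\p_G\cU(I,G_0)=L+O(TR^{-1/4})$. By Duhamel's formula,
\[
\|\cT(t,t')-e^{(t-t')L}\|_{\cG_s\to\cG_s}\leq R^{-1/5}e^{\sigma(t-t')}.
\]
Since $G_0$ is even, $\cT$ preserves parity and $\p_E\cU(I,G_0)B_{\rm o}$ is odd. So $B_{\rm o}$ does not contribute to $\langle\zeta,\Phi\rangle$.

Next, $LG_0=L(G_0-tU)$, so Lemma \ref{lem:U}(4) gives $\p_E\cU(I,G_0)B=Y+O(R^{-2/5})$. As $Y=\Pi Y$, Lemma \ref{lem:lin} gives
\[
\langle e^{tL}Y,\Phi\rangle=\langle Y,e^{tL_0}\Phi\rangle=e^{\sigma t}\big(\langle Y,\Phi\rangle+O(TR^{-5/4})\big).
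\]
Therefore, uniformly in $t'\leq t$,
\[
a(t,t'):=e^{-\sigma(t-t')}\big\langle\cT(t,t')\,\p_E\cU(I,G_0(t'))B,\Phi\big\rangle=\langle Y,\Phi\rangle+o(R^{-1/4})\simeq R^{-1/4}.
\]
By \eqref{eq:h}, $\int_0^{t'}h\geq(t'-1)_+-R^{-1/10}$. For $2\leq t\leq S/2$ we deduce
\[
\langle\zeta(t),\Phi\rangle=\gamma e^{\sigma t}\Big(\int_0^te^{-\sigma t'}a(t,t')\Big(\int_0^{t'}h\Big)\ud t'+O(R^{-90})\Big)\gtrsim R^{-1/4}\gamma e^{\sigma t}.
\]
Hence $\mathsf y(t):=\log\big(\|\zeta(t)\|_0/(\gamma e^{\sigma t})\big)$ lies in $[-\log R,6\log R]$ on $[S/4,S/2]$.

\paragraph{Lower bound up to time $t_*$:} We use the Dirichlet quotient, as in \cite{an}. Consider the times $t\geq S/4$ up to which $\mathsf y\geq-50\log R$. Since $\det(I+G')=\det(I+G)$, we have
\[
\|(1-\Pi)\zeta\|_0=\|\tr\zeta\|_0\lesssim\eta\|\zeta\|_0.
\]
With \eqref{eq:diff} and \eqref{eq:up}, this gives $\dot\zeta=L_0\zeta+F$ with $\|F\|_0\lesssim\eta\|\zeta\|_0$. Let $Q=\langle L_0\zeta,\zeta\rangle/\|\zeta\|_0^2$. Then
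\[
\dot{\mathsf y}=Q-\sigma+O(\eta),\qquad\dot Q=\frac{2\langle(L_0-Q)\zeta,(L_0-Q)\zeta+F\rangle}{\|\zeta\|_0^2}\geq-C\eta^2.
\]
By the mean value theorem, $\dot{\mathsf y}\geq-28S^{-1}\log R$ at some time in $[S/4,S/2]$. At all later times we then have $\dot{\mathsf y}\geq-28S^{-1}\log R-C\eta$. Integrating from $S/2$, over a time at most $3S/2$, we find $\mathsf y\geq-44\log R$. By continuity, this bound holds on the whole of $[S/4,t_*]$.

\paragraph{Conclusion:} Since $\|\zeta\|_0\leq1$, the last bound forces $t_*<2S$. Together with \eqref{eq:up} it gives $\|\zeta(t_*)\|_s\leq R^{50}\|\zeta(t_*)\|_0\leq R^{50}$. By the definition of $t_*$, we must have $\|G'(t_*)\|_2=\eta$. Interpolating as in \eqref{eq:alg},
\[
\eta/2\leq\|\zeta(t_*)\|_2\lesssim R^{100/s}\|\zeta(t_*)\|_0=R^{1/20}\|\zeta(t_*)\|_0.
\]
Since $\|G\|_0\leq R^{-1/5}$, it follows that $\|G'(t_*)-G'(0)\|_0\gtrsim R^{-1/10}$. By \eqref{eq:ode} and the Cauchy--Schwarz inequality, $\int_0^{t_*}\|\cU(E',G')\|_0^2\gtrsim R^{-1/5}/T$, which is much larger than $R^{-1/4}$.
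\end{proof}

\subsection{Proof of Theorem \ref{thm:2}}

Constants may now depend on $\Omega$, $x_0$ and $\rho_*$, but not on $R_1$ or on the indices $n,m,N$.

\paragraph{The scales:} Let $R_1$ be large and $R_{n+1}=R_n^{1+\kappa/(4M)}$. We index by $n$ the objects associated above with $R=R_n$. The rate, the size and the position of the $n$-th layer are given by
\[
\lambda_n=\eps_n^{-2}=R_n^{2M},\qquad r_n=\exp(-T_n^{1/8}),\qquad\ell_n=\lambda_n^4r_n,\qquad a_n=x_0+\ell_ne_z.
\]
We also set $\lambda_0=1$. For $n\geq1$ we have $\lambda_{n+1}/\lambda_n=T_n^{1/2}$. For any fixed $A$ and $R_1$ large, we have
\begin{equation}\label{eq:scales}
r_n\leq R_{n+1}^{-A},\qquad r_{n+1}\leq r_n^A\qquad\text{for all }n.
\end{equation}
We consider data of the form
\begin{equation}\label{eq:data}
\rho_*+\sum_{n=1}^{N+1}\frac{\lambda_n}{r_n}\varrho_n^0\Big(\frac{x-a_n}{r_n}\Big),
\end{equation}
where $\varrho_n^0$ has zero mean, is supported in $B_{3R_n}$, and satisfies $\|\varrho_n^0\|_{L^\infty}\leq C$ and $\|\varrho_n^0\|_{L^1}\leq CR_n^{d-1}$. On the support of the $n$-th term we have $|x-x_0|\simeq\ell_n$ and $|\log\ell_n|\simeq T_n^{1/8}$, and this term is $O(\lambda_n^5/\ell_n)$. So these data obey the bound of Theorem \ref{thm:2} with $\alpha=80M/\kappa+1$. In particular they are uniformly bounded in $L^q$ for each $q<d$.

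Each datum \eqref{eq:data} is bounded, hence has a unique global solution, with flow $X$. By Lemma \ref{lem:comp} and uniqueness, the flow depends continuously on the datum, for fixed $N$. Let $\rho_n$ be the $n$-th term transported by $X$. Set $u_n=K*\rho_n$, $W_n=u-u_n$ and $c_n(t)=X(t,a_n)$. In the units of the $n$-th layer, define
\[
\tilde\rho_n(t,y)=\frac{r_n}{\lambda_n}\rho_n\Big(\frac t{\lambda_n},c_n+r_ny\Big),\qquad
w_n(t,y)=\frac{W_n(t/\lambda_n,c_n+r_ny)-W_n(t/\lambda_n,c_n)}{\lambda_nr_n},
\]
where $c_n$ is evaluated at time $t/\lambda_n$. Then $\tilde\rho_n$ solves \eqref{eq:driven} with the field $w_n$. We write $\tilde u_n=K*\tilde\rho_n$.

\paragraph{The layers stay apart:} We claim that for all data \eqref{eq:data}, for $t\leq T_1/\lambda_1$, $m>n$ and $j\geq1$,
\begin{equation}\label{eq:geom}
\begin{gathered}
\supp\rho_n\subset B\big(c_n,Cr_nR_n^2(1+\lambda_nt)\big),\qquad|c_n-c_m-\ell_ne_z|\leq C\ell_nt+\ell_m,\\
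|\nabla^jW_n|\leq C_j\ell_n^{1-j}\quad\text{on }B(c_n,\ell_n/2).
\end{gathered}
\end{equation}
The velocity is bounded independently of $R_1$, and $T_1/\lambda_1$ is small. So the density stays in a fixed compact subset of $\Omega$, and the part coming from $\rho_*$ stays at a fixed distance from the layers. Assume, as is true initially, that $\supp\rho_n\subset B(c_n,\ell_n/10)$ and $|c_n-c_m-\ell_ne_z|\leq\ell_n/10$ for all $m>n$. We have
\[
\|\rho_m\|_{L^1}\leq\lambda_m^{-1}\ell_m^{d-1},\qquad\|u_m\|_{L^\infty}\leq\lambda_mr_mR_m^2\leq\ell_m.
\]
Indeed $|\tilde u_m|\lesssim R_m^{4/3}$ if $d=3$, and $|\tilde u_m|\lesssim R_m\log\lambda_m$ if $d=2$, using the zero mean. For $m\neq n$, the support of $\rho_m$ is at distance at least $\max(\ell_m,\ell_n)/4$ from $B(c_n,\ell_n/2)$. Summing over $m$ gives the bound on $\nabla^jW_n$. Likewise $u-\sum_{m\geq n}u_m$ is $C$-Lipschitz on $B(c_n,2\ell_n)$.

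The distance $b(t)$ from $c_n$ to a particle of $\rho_n$ therefore satisfies $\dot b\leq Cb+2\lambda_nr_nR_n^2$. Also $|\dot c_n-\dot c_m|\lesssim\ell_n$ for $m>n$. This gives the first line of \eqref{eq:geom}, which strictly improves our assumption. The claim follows by continuity.

Two consequences will be used. First, $[w_n]\lesssim R_n/\lambda_n$, so $w_n$ restricts to an element of $\cW_{\eps_n}$. Second, consider the moment $m_n(t)=\int y\,\tilde\rho_n\ud y$. We have $\int\tilde\rho_n=0$, $\int\tilde\rho_n\tilde u_{n,z}=-\|\nabla\tilde u_n\|_{L^2}^2$ and $|w_n(y)|\lesssim|y|/\lambda_n$. Hence, for $t\leq T_n$,
\begin{equation}\label{eq:energy}
|m_n(t)|\lesssim T_nR_n^{d+1},\qquad\Big|m_{n,z}(t)-m_{n,z}(0)+\int_0^t\|\nabla\tilde u_n\|_{L^2}^2\Big|\leq R_n^{-1}.
\end{equation}
This holds however strongly the layer has been deformed.

\paragraph{The reference solution:} Fix $N$ and take $\varrho_{N+1}^0=0$. Given $(v_1,\dots,v_N)\in\prod_n\cW_{\eps_n}$, set $\varrho_n^0=(\id+\xi_n)_\#\varrho_n$, where $\nabla\xi_n=G_{v_n}(0)$. The corresponding solution provides fields $(w_1,\dots,w_N)$ in the same closed convex set. They are bounded in $C^{s+4}$ by \eqref{eq:geom}. For fixed $N$ they are also uniformly Lipschitz in time, being integrals of smooth kernels against densities moving at bounded speed. The map $(v_n)\mapsto(w_n)$ is thus continuous and compact, and has a fixed point by Schauder's theorem.

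We call the resulting solution the reference solution, and denote its datum by $\rho_0^N$. By uniqueness for \eqref{eq:driven}, its $n$-th layer is described on $[0,T_n]$ by the solution $G_{w_n}$ of Proposition \ref{prop:quiet}.

\paragraph{The cascade:} For $\theta\in[0,1]$, we keep $\varrho_1^0,\dots,\varrho_N^0$ and add the seed
\[
\varrho_{N+1}^0=\theta R_{N+1}^{-1}\p_z\big(b_0(z)\chi_{R_{N+1}}\big),\qquad b_0\in C_c^\infty(-1,1),\quad\int b_0\int\chi=1.
\]
Its vertical moment is $-\theta R_{N+1}^{d-2}$. Primes will refer to the solution with $\theta=1$. Set $e_n=R_n^{2-d}(m_{n,z}-m'_{n,z})$. We prove by descending induction that, for $1\leq n\leq N+1$,
\begin{equation}\label{eq:ind}
e_n\geq-2R_n^{-2/5}\ \text{ on }[0,T_n],\qquad e_n\geq R_n^{-1/4}\ \text{ on }[T_n^{1/4},T_n].
\end{equation}
For $n=N+1$, \eqref{eq:energy} gives $e_n\geq1/2$. For $n\leq N$, \eqref{eq:energy} and Proposition \ref{prop:quiet} give
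\[
e_n(t)\geq R_n^{2-d}\int_0^t\|\nabla\tilde u_n'\|_{L^2}^2-2R_n^{-2/5}.
\]
It is therefore enough to check that Proposition \ref{prop:trig} applies to $w_n$ and $w_n'$ with $2S\leq T_n^{1/4}$, assuming \eqref{eq:ind} at level $n+1$. We write $R=R_n$, $\eps=\eps_n$ and
\[
\gamma_0=\frac{\lambda_{n+1}}{\lambda_n}\Big(\frac{r_{n+1}}{\ell_n}\Big)^d,\qquad\gamma=e^{-\sigma S}=\frac{\gamma_0}{4\pi}R_{n+1}^{d-9/4}.
\]
Then $S\simeq T_{n+1}^{1/8}$, so $\log^2R\leq S\leq T_n^{1/4}/2$. Let $t\leq t_*$, in the units of the $n$-th layer. By uniqueness for \eqref{eq:driven}, this layer is described by $(E,G)$ and $(E',G')$ in the two solutions. We split $w_n'-w_n$ into three contributions.

\emph{(a) The field $u_{n+1}$.} The time of layer $n+1$ is $T_n^{1/2}t\leq T_{n+1}$. This layer has zero mean, so we expand $K$ to first order around $c_{n+1}$ and use \eqref{eq:geom}. In each solution, its contribution to $w_n$ is
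\[
\gamma_0\,\mathcal B\big(m_{n+1}(T_n^{1/2}t)\big)y+O(R^7\eps^2\gamma),\qquad\mathcal B(m)=-\nabla(m\cdot\nabla K)(e_z),
\]
the error being measured in $[\,\cdot\,]$. By the symmetry of $K$, the matrix $\mathcal B(m)$ is odd when $m$ is horizontal. The matrix $\mathcal B(e_z)$ is trace-free and commutes with the isometries fixing $e_z$. Its last diagonal entry is $\p_z^2\mathcal O_{zz}(e_z)=(d-1)/(4\pi)$, so $\mathcal B(e_z)=-B/(4\pi)$. The contribution to $w_n'-w_n$ is thus
\[
\gamma(hB+B_{\rm o})y+O(R^7\eps^2\gamma),\qquad h(t)=R_{n+1}^{1/4}\,e_{n+1}(T_n^{1/2}t),
\]
with $B_{\rm o}$ odd. Since $T_n^{1/2}\geq T_{n+1}^{1/4}$, the conditions \eqref{eq:h} follow from \eqref{eq:energy} and from \eqref{eq:ind} at level $n+1$.

\emph{(b) The rest of the field of the smaller layers.} By the zero mean, layer $n+1$ contributes $O(R^7\ell_n^d\gamma)$ through $K_\reg$. The layers $m\geq n+2$ contribute at most $\ell_n^{-C}\sum_m\ell_m$. By \eqref{eq:scales}, both terms are $O(\eps^2\gamma)$.

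\emph{(c) The field of $\rho_*$, of the layers $m<n$, and of layer $n$ through $K_\reg$.} These densities have the same initial data in both solutions. Let $\mathsf d(t)$ be the supremum of $|X'-X|$, up to the physical time $t/\lambda_n$, over the set $\mathcal A$ made of the point $a_n$ and the initial supports of $\rho_*,\rho_1,\dots,\rho_{n-1}$. The positions of the particles of layer $n$ relative to its centre differ by $O(r_nR\,\Xi)$ between the two solutions. By \eqref{eq:geom} and the bound on $\|\rho_m\|_{L^1}$, the contribution to $[w_n'-w_n]$ is at most
\begin{equation}\label{eq:c}
\frac{CR}{\lambda_n\ell_n}\big(\mathsf d+r_nR\,\Xi\big).
\end{equation}

It remains to bound $\mathsf d$. For $m<n$, the time of layer $m$ is at most $T_n^{1/4}T_{n-1}^{-1/2}\leq1$. Lemma \ref{lem:U}(3) and Gronwall's inequality in \eqref{eq:ode} show that its deformation is still $O(R_m^{-1/5})$ in $\cG_s$, in both solutions. Thus each layer $m\leq n$ is a uniformly bi-Lipschitz image of $\varrho_m$. As $\varrho_m$ is bounded and lives in a slab of bounded thickness and width $R_m$, we get
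\[
\Lambda(\rho_m)+\Lambda(\rho_m')\lesssim\lambda_m\log R_m,\qquad m\leq n.
\]
We now compare the velocities of a particle issued from $\mathcal A$ in the two solutions.
\begin{itemize}
\item By \eqref{eq:K}, the density $\rho_*$ and the layers $m<n$ contribute $O(\lambda_{n-1}\log R\;\mathsf d)$.
\item For the particle issued from $a_n$, the field $u_n$ contributes $O(\lambda_n\log R\;r_nR\,\Xi)$, again by \eqref{eq:K}. All other contributions of layer $n$ are $O(\mathsf d+r_nR\,\Xi)$, since $\|\rho_n\|_{L^1}\leq\ell_n^{d-1}$.
\item The layers $m>n$ have zero mean and lie at distance at least $\ell_n/4$. As in (a) and (b), they contribute $O(\lambda_n\ell_nR^6\gamma)$.
\end{itemize}
Altogether,
\[
\mathsf d(t)\lesssim\int_0^t\Big(\frac{\lambda_{n-1}}{\lambda_n}\log R\;\mathsf d+\ell_nR^6(\gamma+\Xi)\Big).
\]
Since $T_n^{1/4}\lambda_{n-1}\lambda_n^{-1}\log R\leq1$, Gronwall's inequality gives $\mathsf d\leq\ell_nR^7(\gamma+\Xi)$. So \eqref{eq:c} is at most $R^9\eps^2(\gamma+\Xi)$.

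Adding (a), (b) and (c) proves \eqref{eq:H}, and hence \eqref{eq:ind}.

\paragraph{Passage to the limit:} Extract a subsequence in $N$ along which each $\varrho_n^0$ converges weakly-$*$ in $L^\infty$. Then $\rho_0^N$ converges weakly in $L^q$, $1<q<d$, to a function $\rho_0$ satisfying the bound of the theorem. The seed tends to $0$ in these spaces, uniformly in $\theta$.

Given $\tau>0$, fix $n$ with $t_n:=T_n/\lambda_n\leq\tau$. For $N\geq n$, let $Z^N(\theta)=\int z\,\rho_n(t_n)\ud x$, computed for the solution with parameter $\theta$. This function is continuous in $\theta$ and bounded uniformly in $N$. By \eqref{eq:ind},
\[
Z^N(0)-Z^N(1)\geq z_n:=\lambda_nr_n^dR_n^{d-9/4},
\]
which does not depend on $N$. We may assume that $Z^N(0)$ converges to some $Z$. For each $\nu\in[0,z_n]$, choose $\theta_N$ with $Z^N(\theta_N)=Z^N(0)-\nu$. By Lemma \ref{lem:comp}, a subsequence of the corresponding solutions converges to a global solution $(\rho^\nu,u^\nu)$ with datum $\rho_0$.

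The density $\rho^\nu$ is bounded in $L^q$ for all $q<d$, and has compact support in $\R^d$ on bounded time intervals. By Proposition \ref{prop:dl} it is renormalized and equimeasurable with $\rho_0$. Being weakly continuous with constant norm, it is continuous in $L^q$ for $1<q<d$, and so also in $L^1$.

Finally, the $n$-th layers converge weakly, uniformly on $[0,t_n]$, to the solution of the transport equation with velocity $u^\nu$ whose datum is the $n$-th term of $\rho_0$. By Proposition \ref{prop:dl}, this solution is determined by $u^\nu$ on $[0,t_n]$. Its vertical moment at time $t_n$ is $Z-\nu$. Different values of $\nu$ therefore give solutions which differ on $[0,\tau]$. \qed

\appendix
\section{Appendix}

\subsection{Proof of Lemma \ref{lem:profile}}\label{ap:profile}

Let $P_0$ be the mollification, at a small scale $\epsilon$, of a fixed non-zero odd continuous piecewise affine function with compact support in $(-1,1)$. Then $\|P_0''\|_{L^1}\leq C$ and $|\supp P_0''|\leq C\epsilon$. We use the classical variational formula for the growth rate \cite{chandra}:
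\[
\sigma=\sup_{k>0,\ \psi\in H^2(\R)\setminus\{0\}}\frac{\int P_0''\psi^2}{J_k(\psi)},\qquad J_k(\psi)=\int k^2\psi^2+2\psi'^2+k^{-2}\psi''^2.
\]
As $\epsilon\to0$, $P_0''$ tends to a finite sum of Dirac masses, one of which has positive weight. Hence $\sigma\geq\sigma_0>0$ for all small $\epsilon$.

Suppose that $J_k(\psi)=1$. Then $\int P_0''\psi^2\leq\|P_0''\|_{L^\infty}k^{-2}$. We also have $\|\psi\|_{L^\infty}^2\leq k^{-1}$, $\|\psi'\|_{L^\infty}^2\leq k$ and $\|\psi''\|_{L^2}\leq k$, so that
\[
\int P_0''\psi^2=2\int P_0(\psi'^2+\psi\psi'')\lesssim k+k^{1/2}.
\]
Along a maximizing sequence, $k$ therefore stays in a compact subset of $(0,\infty)$. By weak compactness in $H^2$, the supremum is attained at some $(k,\psi)$. The Euler--Lagrange equation is the stated one. It shows that $\psi$ is smooth and decays exponentially with all its derivatives.

Let $\phi=k^2\psi-\psi''$ and $\mathsf g=e^{-k|z|}/(2k)$. Then $\psi=\mathsf g*\phi$ and $\phi=\sigma^{-1}k^2\mathsf g*(P_0''\psi)$. If $\phi$ vanished outside $\supp P_0''$, we would have
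\[
\|\psi\|_{L^\infty}\leq\frac{|\supp P_0''|\,\|P_0''\|_{L^1}}{4\sigma_0}\|\psi\|_{L^\infty},
\]
which is false for small $\epsilon$. We fix such an $\epsilon$, and $\beta$ exists.

Finally, let $\xi\in H^1$ be divergence-free, and take its Fourier transform in $x_h$. At the frequency $k_h$ we have $|k_h||\hat\xi_h|\geq|\p_z\hat\xi_z|$, and likewise for the $z$-derivatives. Hence $\int(|k_h|^2|\hat\xi|^2+|\p_z\hat\xi|^2)\ud z\geq J_{|k_h|}(\hat\xi_z)$, where $J$ is extended to complex functions. Plancherel's theorem gives the last assertion. \qed

\subsection{Proof of Lemma \ref{lem:lin}}\label{ap:lin}

\paragraph{Item 1:} For divergence-free $\xi$ and $\vphi$,
\begin{equation}\label{eq:form}
\int L\nabla\xi:\nabla\vphi=\int P\tr(\nabla\xi\nabla\vphi)=\int\vphi\cdot\nabla^2P\,\xi.
\end{equation}
This form is symmetric, and $\nabla^2P=0$ on the support of $\cP g$.

\paragraph{Item 2:} Let $g^\sharp=\p_1\big(k^{-1}\psi(z)\sin(kx_1)\chi_{R/4}\big)$ and $\Phi=R^{-1/2}\nabla\cP g^\sharp$. This field is even and $\|\Phi\|_0\lesssim1$. Since $\chi_R=1$ on its support, \eqref{eq:pol} and \eqref{eq:form} give, for divergence-free $\vphi$,
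\[
\int(L-\sigma)\Phi:\nabla\vphi=-R^{-1/2}\int\big(P_0''\Delta_hg^\sharp+\sigma\Delta^2g^\sharp\big)\vphi_z.
\]
By the equation for $\psi$, the bracket equals $\p_1F$, where every term of $F$ contains a derivative of $\chi_{R/4}$. So $\|F\|_0\lesssim R^{-1/2}$, and $\|(L-\sigma)\Phi\|_0\lesssim R^{-1}$. As $LU=0$, this implies $\langle U,\Phi\rangle=O(R^{-5/4})$.

For any matrix $Z$ and $i<d$, the commutator $[B,Z]$ has entries $dZ_{iz}$ and $-dZ_{zi}$ at the places $(i,z)$ and $(z,i)$. Its other entries vanish. Dropping the derivatives of the cut-off and averaging $\sin^2(kx_1)$, we find
\[
\langle[B,U],\Phi\rangle=\frac d2R^{-1/4}k^2\int\chi(4x_h)^2\ud x_h\int(\beta''\psi''-k^4\beta\psi)\ud z+O(R^{-5/4}).
\]
On the support of $\beta$ we have $\psi''''-k^4\psi=-2k^2(k^2\psi-\psi'')$. The last integral is therefore negative, and $\langle Y,\Phi\rangle\simeq R^{-1/4}$.

\paragraph{Item 3:} We first show that $L_0\leq\sigma+CR^{-1/3}$. Let $Z=\Pi Z$ with $\|Z\|_{L^2}=1$. Write $Z=Z_\flat+\nabla\xi$, where $Z_\flat$ contains the frequencies of modulus less than $R^{-2/3}$. Then $\|\xi\|_{L^2}\leq R^{2/3}$, and Bernstein's inequality in $z$ gives $\|Z_\flat\|_{L^2(|z|<1)}\lesssim R^{-1/3}$. Let $\xi^\sharp\in H^1$ be the Leray projection of $\chi_R\xi$. Since $\|\,|\nabla\chi_R|\,\xi\|_{L^2}\lesssim R^{-1/3}$, we have $\nabla\xi^\sharp=\chi_R\nabla\xi+O(R^{-1/3})$ in $L^2$. By Lemma \ref{lem:profile},
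\[
\int P\tr(Z^2)=\int P_0\tr\big((\nabla\xi^\sharp)^2\big)+O(R^{-1/3})=\int P_0''(\xi^\sharp_z)^2+O(R^{-1/3})\leq\sigma+CR^{-1/3}.
\]
This gives the bound on $\cG_0$.

The iterated commutators of $L_0$ with $D$ are bounded on $\cG_0$, because all $D^aP$ are bounded. Induction on the number of derivatives gives
\begin{equation}\label{eq:group}
\|e^{tL_0}\|_{\cG_s\to\cG_s}\lesssim T^se^{\sigma t}\quad(0\leq t\leq T),\qquad\|e^{itL_0}\|_{\cG_s\to\cG_s}\lesssim(1+|t|)^s\quad(t\in\R).
\end{equation}
We conclude with the identity
\[
e^{tL}=e^{tL_0}\Pi+(1-\Pi)+\int_0^te^{t'L_0}L(1-\Pi)\ud t'
\]
and with $T^{s+5}=R^{1/100}$.

\paragraph{Item 4:} The spectrum of $L_0$ lies in a fixed compact interval. By Fourier inversion and \eqref{eq:group}, the norm of $F(L_0)$ on $\cG_s$ is bounded by the $C^{s+2}$ norm of $F$ on a slightly larger interval. Let $\vartheta$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Set
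\[
\cI_0f(t)=\int_0^te^{(t-t')L_0}\vartheta(TL_0)f(t')\ud t'-\int_t^Te^{(t-t')L_0}\big(1-\vartheta(TL_0)\big)f(t')\ud t'.
\]
The functions of $L_0$ appearing here have $C^{s+2}$ norm $O(T^{s+2})$. So $\cI_0$ is a right inverse of $\p_t-L_0$ of norm $O(T^{s+3})$, and it commutes with $\Pi$. With $f_1(t)=\int_0^t(1-\Pi)f$, the operator $\cI f=f_1+\cI_0(\Pi f+Lf_1)$ is a right inverse of $\p_t-L$ of norm $O(T^{s+4})$. All these operators preserve parity. \qed

\subsection{Proof of Lemma \ref{lem:U}}\label{ap:U}

Set $A=(I+G)^{-1}$ and $J=\det(I+G)$. Given a matrix field $\Sigma$, we look for $Z\in\cG_0$ and $\mathsf p\in L^2$ such that $\tr(ZA)=0$ and
\begin{equation}\label{eq:lag}
\int J\,(EZAE^{-1}):(E\nabla\vphi AE^{-1})-\mathsf p\tr(\nabla\vphi A)=\int\Sigma:\nabla\vphi\qquad\text{for all }\nabla\vphi\in\cG_0.
\end{equation}
At $(E,G)=(I,0)$ this is the Stokes system. It is solved by bounded Fourier multipliers, also with a non-zero divergence, and $Z=\Pi\Sigma$. In general, the coefficients differ from this case by analytic functions of $(E,G(x))$ vanishing at $(I,0)$. The unique solution $Z=\cM(E,G)\Sigma$ is then given by a Neumann series. Let $P_1$ be the compactly supported primitive of $P_0$. We define $\cU(E,G)=\cM(E,G)\Sigma(E,G)$, with
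\[
\Sigma(E,G)=E_{zz}\big(P(I-A)^\top-P_1\nabla\chi_R^2\otimes e_z\big)+P\sum_{i<d}E_{zi}\,e_i\otimes e_z-(E^\top e_z)\otimes\nabla\Delta g.
\]

\paragraph{Item 1:} The density $X_\#\varrho$ has zero mean, so $\nabla u$ and the pressure $p$ belong to $L^2$. Test the Stokes equation with $(E\vphi)\circ X^{-1}$ and change variables. We obtain the left-hand side of \eqref{eq:lag}, with $Z=\nabla(E^{-1}u\circ X)$ and the pressure $J\,p\circ X$. The right-hand side is
\[
-\int\varrho\,(E^\top e_z)\cdot\vphi=\int\big((E^\top e_z)\otimes(Pe_z-\nabla\Delta g)\big):\nabla\vphi.
\]
Write $J\,p\circ X=\mathsf p-E_{zz}P$, and use
\begin{gather*}
\p_z\vphi_z-\tr(\nabla\vphi A)=(I-A)^\top:\nabla\vphi-\div_h\vphi_h,\\
\int P\div_h\vphi_h=\int P_1\nabla_h\chi_R^2\cdot\p_z\vphi_h.
\end{gather*}
This gives \eqref{eq:lag} with $\Sigma=\Sigma(E,G)$. The symmetry follows from the formulas, since $P$ and $g$ are even in $x_h$.

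\paragraph{Items 2 and 3:} The map $\cU$ is a power series in $E-I$ and $G$. Its terms are built from products, bounded Fourier multipliers, and either the factor $\Sigma(E,0)$ or a multiplication by $P$. We have $\|\Sigma(E,0)\|_s\lesssim R^{1/2}$. Together with \eqref{eq:alg}, this gives the regularity of $\cU$ and item 2.

If $|E-I|\leq R^{-1}$, then $\Sigma(E,0)=-e_z\otimes\nabla\Delta g+O(R^{-1/2})$, which is $O(R^{-1/4})$. By \eqref{eq:pol}, $\Pi(-e_z\otimes\nabla\Delta g)=U$. This gives the estimate on $\cU(E,0)$. Write $\cU(E,G)=\sum_m\cU_m(G,\dots,G)$, with $\cU_m$ $m$-linear. Then $\cU_1=L+O(R^{-1/4})$, both on $\cG_0$ and on $\cG_s$. Moreover \eqref{eq:alg} gives, for every $i$,
\begin{gather*}
\|\cU_m(G_1,\dots,G_m)\|_0\leq C^m\|G_i\|_0\prod_{l\neq i}\|G_l\|_2,\\
\|\cU_m(G_1,\dots,G_m)\|_s\leq C^m\sum_{j}\|G_j\|_s\prod_{l\neq j}\|G_l\|_2.
\end{gather*}
Insert $G'=G+\zeta$ and expand. Every term of $\cU(E,G')-\cU(E,G)$ contains a factor $\zeta$. We have $\|G\|_s\leq\eta$, $\|\zeta\|_2\leq2\eta$ and $\|\zeta\|_2\leq\|\zeta\|_s$. So the terms with $m\geq2$ sum to $O(\eta\|\zeta\|_j)$ for $j=0,s$, which proves item 3.

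\paragraph{Item 4:} For $E=e^{tB}$ we have $\Sigma(E,G)=e^{(1-d)t}\Sigma(I,G)$. Since $B$ is symmetric, differentiating \eqref{eq:lag} gives $\big(\p_E\cM(I,0)B\big)\Sigma=-2\Pi[B,\Pi\Sigma]$. Replacing $0$ with $G$ changes $\cM$ and $\p_E\cM$ by $O(\|G\|_s)$. Hence, with $\Sigma=\Sigma(I,G)$,
\[
\p_E\cU(I,G)B=(1-d)\Pi\Sigma-2\Pi[B,\Pi\Sigma]+O(\|G\|_s\|\Sigma\|_s).
\]
It remains to use $\|\Sigma\|_s\lesssim R^{-1/4}+\|G\|_s$ and $\Pi\Sigma=U+LG+O(R^{-1/2}+\|G\|_s^2)$. \qed

\end{document}
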